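\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}

\begin{document}
\title{The spectral gap for higher dynamical degrees on compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Hodge index inequality for closed positive forms of any bidegree, using twisted equations and concentration of mass under a cone condition. We deduce that a dominant meromorphic self-map of a compact K\"ahler manifold has a spectral gap in bidegree $(p,p)$ whenever its dynamical degrees satisfy $\lambda_p^2>\lambda_{p-1}\lambda_{p+1}$. This extends theorems of \cite{BFJ08}, \cite{Tru14} and \cite{DF21} from $p=1$ to every $p$, with the optimal gap. As a corollary, every cohomologically hyperbolic automorphism has simple action on cohomology, and hence a unique measure of maximal entropy, which is mixing and hyperbolic.
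\end{abstract}
\maketitle

\section{Introduction}

Let $f$ be a dominant meromorphic self-map of a compact K\"ahler manifold $(X,\omega)$ of dimension $n\geq2$, with $\int_X\omega^n=1$. All manifolds in this paper are connected. The degrees and the dynamical degrees of $f$ are
\[
\deg_j(f)=\int_X f^*\omega^j\wedge\omega^{n-j},\qquad \lambda_j=\lim_{N\to\infty}\deg_j(f^N)^{1/N},\qquad 0\leq j\leq n,
\]
where we integrate over the set on which $f$ is holomorphic. The limits exist and are at least $1$ \cite{DS05}. We have $\lambda_0=1$, and $\lambda_n$ is the topological degree. Fix $1\leq p\leq n-1$ and put $q=n-p$. The Khovanskii--Teissier inequalities give $\lambda_p^2\geq\lambda_{p-1}\lambda_{p+1}$, and our subject is the strict case
\begin{equation}\label{gap}
\lambda_p^2>\lambda_{p-1}\lambda_{p+1}.
\end{equation}
The map $f$ is called \emph{cohomologically hyperbolic} if one dynamical degree exceeds all the others. If that degree is $\lambda_p$, then \eqref{gap} holds. The map is called \emph{$p$-stable} if $(f^N)^*=(f^*)^N$ on $H^{p,p}(X)$ for all $N$, as is the case for holomorphic maps. For $p=1$, the consequences of \eqref{gap} are known.

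\begin{prop}\label{known}
Suppose that $\lambda_1^2>\lambda_2$.

\textbf{a.} \textup{(\cite{BFJ08} for $n=2$, \cite{DF21} in general.)} If $[\omega]$ is proportional to an ample class, there is a $c>0$ such that $\deg_1(f^N)=c\lambda_1^N+O(\rho^N)$ for every $\rho>\sqrt{\lambda_2}$.

\textbf{b.} \textup{(\cite{Tru14}.)} If $f$ is $1$-stable, then $\lambda_1$ is a simple eigenvalue of $f^*$ on $H^{1,1}(X)$, and the other eigenvalues have modulus at most $\sqrt{\lambda_2}$.
\end{prop}

Both statements rest on the Lorentzian signature of the intersection form on $H^{1,1}$, a property that the Hodge--Riemann form on $H^{p,p}$ lacks in general. For $2\leq p\leq n-2$, analogues are known in special families, such as monomial maps \cite{FW12}. To our knowledge the general case has been open, even for automorphisms of projective fourfolds.

This matters for the ergodic theory of $f$. Guedj conjectured that a cohomologically hyperbolic map has a unique measure of maximal entropy, and that this measure is mixing and hyperbolic (see \cite{Gue10}). For automorphisms these properties were proved in \cite{DS10} and \cite{DTD12} under the additional hypothesis of \emph{simple action on cohomology}: the dominant degree $\lambda_p$ is an algebraically simple eigenvalue of $f^*$ on $H^{p,p}(X)$, and no other eigenvalue has the same modulus. We will see that this hypothesis always holds.

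Our first result is a substitute for the Hodge index theorem in bidegree $(p,p)$.

\begin{thm}[Hodge index inequality in higher bidegree]\label{index}
Let $Z$ be a compact K\"ahler manifold of dimension $n$. Let $A,B\in H^{1,1}(Z,\mathbb R)$ be nef classes with $A^n>0$ and $B^n>0$, and put $\delta_j=A^j\cdot B^{n-j}$. If $u$ and $v$ are smooth, closed, strongly positive forms of bidegrees $(p,p)$ and $(q,q)$, then
\[
\left|\int_Z u\wedge v-\frac{(u\cdot B^q)(A^p\cdot v)}{\delta_p}\right|
\leq C_n\sqrt{\delta_{p-1}\delta_{p+1}}\;\frac{u\cdot A^q}{A^n}\;\frac{B^p\cdot v}{B^n},
\]
where $C_n$ depends only on $n$.
\end{thm}

Since the constant does not depend on $Z$, the inequality can be used on all bimeromorphic models of $X$ at once. By a \emph{model} we mean a modification $X'\to X$ with $X'$ a compact K\"ahler manifold. Any two models are dominated by a third. Let $\cZ^j$ be the space of smooth, closed, real $(j,j)$-forms on models, each form being identified with its pull-backs to higher models. It is spanned by the cone $\cP^j$ of strongly positive forms. For $u\in\cP^j$ we put $\|u\|=\int u\wedge\omega^{n-j}$. Resolving indeterminacies gives a linear map $f^*:\cZ^j\to\cZ^j$ which preserves $\cP^j$, and on this space $(f^N)^*=(f^*)^N$ for every $f$.

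\begin{thm}\label{main}
Suppose that \eqref{gap} holds. There are linear forms $\ell_-$ on $\cZ^p$ and $\ell_+$ on $\cZ^q$, with $\ell_-(\omega^p)=1$ and $\ell_+(\omega^q)>0$, which have the following property. For every $\rho>\sqrt{\lambda_{p-1}\lambda_{p+1}}$ there is a constant $C$ such that
\[
\left|\int (f^N)^*u\wedge v-\lambda_p^N\,\ell_-(u)\,\ell_+(v)\right|\leq C\rho^N\|u\|\,\|v\|
\]
for all $N\geq0$, $u\in\cP^p$ and $v\in\cP^q$.
\end{thm}

Neither projectivity nor stability is assumed. Let us call a linear form on $\cZ^p$ \emph{basepoint free} if it is the pointwise limit of a net of functionals $u\mapsto\int u\wedge v_i$ with $v_i\in\cP^q$. These are analytic counterparts of the basepoint free b-classes of \cite{DF21}.

\begin{coro}\label{spectral}
Suppose that \eqref{gap} holds, and put $\rho_0=\sqrt{\lambda_{p-1}\lambda_{p+1}}$.

\textbf{a.} There is a $c>0$ such that $\deg_p(f^N)=c\lambda_p^N+O(\rho^N)$ for every $\rho>\rho_0$.

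\textbf{b.} If $f$ is $p$-stable, then $\lambda_p$ is an algebraically simple eigenvalue of $f^*$ on $H^{p,p}(X)$, and the other eigenvalues have modulus at most $\rho_0$.

\textbf{c.} Let $\ell\neq0$ be a complex linear combination of basepoint free linear forms on $\cZ^p$. If $\ell\circ f^*=z\ell$ with $|z|>\rho_0$, then $z=\lambda_p$ and $\ell$ is a multiple of $\ell_-$.
\end{coro}

\begin{coro}\label{ergodic}
Every cohomologically hyperbolic automorphism of a compact K\"ahler manifold has simple action on cohomology. It has a unique invariant probability measure of maximal entropy, and this measure is mixing and hyperbolic.
\end{coro}

Corollary \ref{ergodic} settles the part of Guedj's conjecture recalled above for automorphisms. We do not treat the ergodic theory of non-invertible or meromorphic maps, nor the distribution of periodic points.

The hypothesis \eqref{gap} and the bound $\rho_0$ are optimal. Let $X=E^n$ for an elliptic curve $E$, and let $f$ be given by an integer matrix with eigenvalues $|z_1|\geq\dots\geq|z_n|>0$. Then $\lambda_j=|z_1\cdots z_j|^2$. Besides $\lambda_p$, the map $f^*$ has on $H^{p,p}(X)$ the eigenvalue $z_1\cdots z_p\,\overline{z_1\cdots z_{p-1}z_{p+1}}$, whose modulus is exactly $\rho_0$. If \eqref{gap} fails, this modulus is $\lambda_p$.

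\medskip

We now describe the proofs and where their ingredients come from.

We first prove Theorem \ref{index} when $u$ and $v$ are pointwise bounded with respect to K\"ahler forms $a$ and $b$. Linear algebra replaces $u$ and $v$ by $(1,1)$-forms, at the cost of an acceptable error. These forms are not closed, but they become closed after multiplication by $a^{p-1}\wedge b^{q-1}$. A twisted linear equation then shows that they obey a Hodge index theorem. This last step adapts the proof of the mixed Hodge index theorem \cite{Gro90}; for non-closed forms on surfaces, compare \cite{Buc99}. The bounded case would suffice for Corollary \ref{ergodic}.

To remove the pointwise bounds we use the scheme that Ballal \cite{Bal21} applies to the deformed Hermitian Yang--Mills equation, following \cite{DP04}, \cite{Che21} and \cite{DP21}. The freedom in the right-hand side of a twisted equation turns a numerical inequality into a current satisfying a convex cone condition. Local regularizations of the current are then glued without losing that condition. Here the cone condition is $u\wedge a^q\leq a^n$. We concentrate mass in the dual form due to Chiose \cite{Chi16}, which is based on Lamari's lemma \cite{Lam99} and was developed in \cite{Xia15} and \cite{Pop16}. We regularize with Bergman kernels, as in \cite{Dem92}, and control their curvature by Berndtsson's computation \cite{Ber09}. For the $J$-equation, that is, for $p=1$ and $u$ K\"ahler, such a duality and such a regularization were obtained by Liu \cite{Liu26}.

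Theorem \ref{main} follows by applying Theorem \ref{index} to consecutive iterates of $f$. Intersection inequalities between iterates were used by Xie \cite{Xie24} to study the dynamical degrees themselves.

\section{The cone conditions}

This section contains the pointwise statements that we need. The symbol $C_n$ denotes a constant depending only on $n$, which may change from line to line. We identify a real $(1,1)$-form $S$ with a Hermitian form, and write $S(\zeta)$ for its value on a vector $\zeta$. If $S>0$, then $|\cdot|_S$ is the norm on forms for which the monomials $dz_I\wedge d\bar z_J$ of an $S$-unitary coframe are orthonormal. We put $e_{i\bar j}=\sqrt{-1}dz_i\wedge d\bar z_j$, $e_i=e_{i\bar i}$ and $e_I=\bigwedge_{i\in I}e_i$. For numbers $t_i$ we put $t_I=\prod_{i\in I}t_i$.

Recall that a $(p,p)$-form is strongly positive if, at each point, it is a sum of forms $\bigwedge_{j=1}^p\sqrt{-1}\alpha_j\wedge\bar\alpha_j$ with $\alpha_j$ of type $(1,0)$.

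\begin{defn}[Cone condition for smooth forms]
Let $u$ be a strongly positive $(p,p)$-form. For a $(1,1)$-form $S>0$, put
\[
F_u(S)=\frac{u\wedge S^q}{S^n}.
\]
We say that $S$ satisfies the cone condition $\Gamma_u$ if $S>0$ and $F_u(S)\leq1$.
\end{defn}

Thus $S$ is a subsolution of $S^n=u\wedge S^q$, an equation of the kind studied in \cite{FM24}.

\begin{lem}\label{cone}
\textbf{a.} The function $F_u$ is convex, non-increasing and homogeneous of degree $-p$, and $|u|_S\leq C_nF_u(S)$.

\textbf{b.} Let $\theta>0$ and $\kappa\geq\max(2,2F_u(\theta))$. For every $T>0$ there is an $S$ with $\theta\leq S\leq\kappa\theta$, $S\leq T+\theta$ and $F_u(S)\leq F_u(T)+\frac12$.
\end{lem}

\begin{proof}
a. By linearity in $u$ and the triangle inequality, we may assume that $u=\bigwedge\sqrt{-1}\alpha_j\wedge\bar\alpha_j$, with $\alpha=(\alpha_1,\dots,\alpha_p):\mathbb C^n\to\mathbb C^p$ surjective. The quotient form $S^\alpha(y)=\min\{S(\zeta):\alpha(\zeta)=y\}$ is concave and non-decreasing in $S$. Computing in an $S$-unitary coframe gives
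\[
\frac{n!}{q!}F_u(S)=|u|_S=\frac1{\det S^\alpha}.
\]
The claims follow, because $1/\det$ is convex and decreasing on positive definite matrices.

b. Diagonalize $T$ in a $\theta$-unitary coframe, with eigenvalues $t_i$. On diagonal forms we have $F_u(\sum s_ie_i)=\sum_{|I|=p}c_I/s_I$, where $c_I\geq0$ and $\sum c_I=F_u(\theta)$. Take $s_i=\min(1+t_i,\kappa)$. For each $I$, either $s_I\geq t_I$ or $s_I\geq\kappa$. Hence $F_u(S)\leq F_u(T)+F_u(\theta)/\kappa$.
\end{proof}

Now let $(Z,\theta)$ be a compact K\"ahler manifold and $u$ a smooth, strongly positive $(p,p)$-form on it. Put $\kappa=\max(2,2\sup_ZF_u(\theta))$ and
\[
\cK_x=\{S:\ \theta_x\leq S\leq\kappa\theta_x,\ F_{u(x)}(S)\leq1\},\qquad x\in Z.
\]
These sets are compact and convex. They contain $\kappa\theta_x$, since $F_u(\kappa\theta)\leq\frac12$. Let $\cK$ be the set of measurable $(1,1)$-forms $S$ with $S_x\in\cK_x$ for almost every $x$.

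\begin{defn}[Cone condition for positive currents]\label{current}
A closed positive $(1,1)$-current $T$ on $(Z,\theta)$ satisfies the cone condition $\Gamma_u$ if $T\geq S$ for some $S\in\cK$.
\end{defn}

The next lemma reduces forms of higher bidegree to $(1,1)$-forms. What matters is that its constants do not depend on the relative position of $a$ and $b$.

\begin{lem}\label{reduce}
Let $a,b>0$ be $(1,1)$-forms on $\mathbb C^n$ and put $\Omega=a^{p-1}\wedge b^{q-1}$. Let $u$ and $v$ be real forms of bidegrees $(p,p)$ and $(q,q)$. There are unique real $(1,1)$-forms $\xi$ and $\eta$ such that
\begin{equation}\label{xieta}
\xi\wedge\Omega=u\wedge b^{q-1},\qquad \eta\wedge\Omega=a^{p-1}\wedge v.
\end{equation}
They satisfy $|\xi|_a\leq C_n|u|_a$ and $|\eta|_b\leq C_n|v|_b$. Moreover, as an inequality between densities,
\begin{equation}\label{error}
|u\wedge v-\xi\wedge\eta\wedge\Omega|\leq C_n|u|_a|v|_b\sqrt{(a^{p-1}\wedge b^{q+1})(a^{p+1}\wedge b^{q-1})}.
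\end{equation}
\end{lem}

\begin{proof}
Choose coordinates in which $b=\sum e_i$ and $a=\sum t_ie_i$. The equation for $\xi$ is
\begin{equation}\label{xi}
(u-\xi\wedge a^{p-1})\wedge b^{q-1}=0.
\end{equation}
Give the monomial $dz_I\wedge d\bar z_J$ the weight $1_I-1_J\in\mathbb Z^n$. Multiplication by $a$ or $b$ preserves weights. In bidegrees $(1,1)$ and $(n-1,n-1)$, the only weights are $0$ and $1_i-1_j$ with $i\neq j$. We can therefore solve \eqref{xi} one weight at a time.

The part of $u$ of weight $1_i-1_j$ is $e_{i\bar j}\wedge\sum_Ku_Kt_Ke_K$, where $K$ runs over the $(p-1)$-element sets avoiding $i$ and $j$, and $|u_K|\leq\sqrt{t_it_j}\,|u|_a$. Such sets exist because $p\leq n-1$. The form $e_{i\bar j}\wedge e_K\wedge b^{q-1}$ is non-zero and independent of $K$. So in this weight \eqref{xi} reads
\[
(p-1)!\,\xi_{i\bar j}=\frac{\sum_Kt_Ku_K}{\sum_Kt_K},
\]
and $|\xi_{i\bar j}|\leq\sqrt{t_it_j}\,|u|_a$.

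Write the parts of weight $0$ of $u$ and of $(p-1)!\,\xi$ as $\sum_{|I|=p}g_It_Ie_I$ and $\sum x_it_ie_i$. Then $|g_I|\leq|u|_a$. Let $M$ be the $\binom np\times n$ matrix with $(Mx)_I=\sum_{i\in I}x_i$. It has rank $n$, since $1\leq p\leq n-1$. Multiplying \eqref{xi} by $e_j$, we see that in weight $0$ it is equivalent to
\[
\sum_{I\not\ni j}t_I(g-Mx)_I=0,\qquad j=1,\dots,n.
\]
The functions $I\mapsto1_{j\notin I}$ and the functions $I\mapsto 1_{j\in I}$ have the same span, because both spans contain the constants. Our system is thus equivalent to $M^{\mathsf T}DMx=M^{\mathsf T}Dg$, where $D=\operatorname{diag}(t_I)$. It has a unique solution. Cramer's rule and the Cauchy--Binet formula give Jacobi's expression for it:
\[
x=\frac{\sum_{\mathcal B}w_{\mathcal B}\,M_{\mathcal B}^{-1}g_{\mathcal B}}{\sum_{\mathcal B}w_{\mathcal B}},\qquad w_{\mathcal B}=(\det M_{\mathcal B})^2\prod_{I\in\mathcal B}t_I.
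\]
Here $\mathcal B$ runs over the sets of $n$ rows for which the submatrix $M_{\mathcal B}$ is invertible. This is a convex combination, and the matrices $M_{\mathcal B}$ do not depend on $t$. Hence $|x_i|\leq C_n|u|_a$.

We have shown that $\xi$ exists, is unique and satisfies the stated bound. It is real by uniqueness. The statements about $\eta$ follow by exchanging $(a,p)$ and $(b,q)$.

Finally, put $w=u-\xi\wedge a^{p-1}$. Then $|w|_a\leq C_n|u|_a$, $w\wedge b^q=0$, and
\[
u\wedge v-\xi\wedge\eta\wedge\Omega=w\wedge v.
\]
Let $\sigma_j$ be the elementary symmetric functions of the $t_i$, and let $m=\sqrt{\sigma_{p-1}\sigma_{p+1}}$. If $I\neq J$ are $p$-element sets, moving an element of $J\setminus I$ from $J$ to $I$ shows that $t_It_J\leq m^2$. The coefficient of $dz_I\wedge d\bar z_J$ in $w$ has modulus at most $\sqrt{t_It_J}\,|w|_a$. So the coefficients with $I\neq J$ are bounded by $m|w|_a$. Let $I_0$ maximize $t_I$. For $I\neq I_0$ we have $t_I\leq\sqrt{t_It_{I_0}}\leq m$, so the same bound holds for the coefficient of $e_I$. Since $w\wedge b^q=0$, the coefficients of the $e_I$ add up to zero, and that of $e_{I_0}$ is bounded by $C_nm|w|_a$. All coefficients of $v$ are bounded by $|v|_b$, and \eqref{error} follows.
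\end{proof}

\section{The twisted equations and concentration of mass}

This section is devoted to Theorem \ref{index}. We begin with bounded forms.

\begin{prop}\label{bounded}
Let $a$ and $b$ be K\"ahler forms on a compact manifold $Y$ of dimension $n$, and put $\delta_j=\int_Ya^j\wedge b^{n-j}$. Let $u$ and $v$ be smooth, closed, real forms of bidegrees $(p,p)$ and $(q,q)$, with $|u|_a\leq1$ and $|v|_b\leq1$ everywhere. Then
\[
\left|\int_Yu\wedge v-\frac1{\delta_p}\int_Yu\wedge b^q\int_Ya^p\wedge v\right|\leq C_n\sqrt{\delta_{p-1}\delta_{p+1}}.
\]
Moreover, $\int_Yu\wedge b^q$ and $\int_Ya^p\wedge v$ have modulus at most $C_n\delta_p$.
\end{prop}

\begin{proof}
Simultaneous diagonalization gives $|u\wedge b^q|\leq C_na^p\wedge b^q$, and likewise for $a^p\wedge v$. This proves the last assertion.

Replacing $(a,u)$ by $(sa,s^pu)$ multiplies both sides of the main inequality by $s^p$. So we may assume that $\delta_{p-1}=\delta_{p+1}=:\varepsilon$. The left side is unchanged if we subtract constant multiples of $a^p$ from $u$ and of $b^q$ from $v$. By the last assertion, we may therefore assume that
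\[
\int_Yu\wedge b^q=\int_Ya^p\wedge v=0,\qquad |u|_a\leq C_n,\qquad |v|_b\leq C_n.
\]
We must show that $|\int_Yu\wedge v|\leq C_n\varepsilon$.

Let $\Omega=a^{p-1}\wedge b^{q-1}$ and $c=a+b$. Let $\mathcal V$ be the space of smooth real $(1,1)$-forms $\gamma$ such that $\gamma\wedge\Omega$ is closed, and put $Q(\gamma,\gamma')=\int_Y\gamma\wedge\gamma'\wedge\Omega$. We claim that
\begin{equation}\label{lorentz}
\gamma\in\mathcal V,\quad Q(\gamma,c)=0\quad\Longrightarrow\quad Q(\gamma,\gamma)\leq0.
\end{equation}
Consider the twisted linear equation
\[
\ddb\phi\wedge c\wedge\Omega=-\gamma\wedge c\wedge\Omega.
\]
Since $c\wedge\Omega$ is closed and strictly positive, the operator on the left is elliptic and self-adjoint, and its kernel consists of the constants. The right side has integral zero, so a smooth solution $\phi$ exists. Alexandrov's inequality for mixed discriminants \cite{Ale38} says that a real $(1,1)$-form $\gamma'$ with $\gamma'\wedge c\wedge\Omega=0$ at a point satisfies $\gamma'^2\wedge\Omega\leq0$ there. Apply it to $\gamma'=\gamma+\ddb\phi$. As $\Omega$ and $\gamma\wedge\Omega$ are closed, Stokes' theorem gives $Q(\gamma,\gamma)=Q(\gamma',\gamma')\leq0$. This proves \eqref{lorentz}. It follows that the symmetric form
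\[
R(\gamma,\gamma')=\frac{Q(\gamma,c)Q(\gamma',c)}{Q(c,c)}-Q(\gamma,\gamma')
\]
is positive semi-definite on $\mathcal V$.

Let $\xi$ and $\eta$ be the smooth forms given by Lemma \ref{reduce}. They lie in $\mathcal V$ by \eqref{xieta}. By \eqref{error} and the Cauchy--Schwarz inequality,
\[
\Big|\int_Yu\wedge v-Q(\xi,\eta)\Big|\leq C_n\varepsilon.
\]
We have $Q(\xi,b)=\int_Yu\wedge b^q=0$. Also, $\xi$ is a difference of two forms lying between $0$ and $C_na$, so $|Q(\xi,a)|$ and $|Q(\xi,\xi)|$ are at most $C_nQ(a,a)=C_n\varepsilon$. Since $Q(c,c)\geq\varepsilon$, we obtain
\[
|Q(\xi,c)|\leq C_n\varepsilon,\qquad R(\xi,\xi)\leq C_n\varepsilon.
\]
The same bounds hold for $\eta$, by symmetry. The Cauchy--Schwarz inequality for $R$ gives $|R(\xi,\eta)|\leq C_n\varepsilon$. Hence $|Q(\xi,\eta)|\leq C_n\varepsilon$, as required.
\end{proof}

To use this for Theorem \ref{index}, we have to turn a bound on $u\cdot A^q$ into a pointwise bound on $u$. In the next two propositions, $(Z,\theta)$ is a compact K\"ahler manifold of dimension $n$, and $u$ is a smooth, closed, strongly positive $(p,p)$-form with
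\begin{equation}\label{numerical}
\int_Zu\wedge\theta^q\leq\int_Z\theta^n.
\end{equation}

\begin{prop}[Concentration of mass]\label{mass}
There is a closed positive current $T\in10[\theta]$ which satisfies the cone condition $\Gamma_u$ in the sense of Definition \ref{current}.
\end{prop}

\begin{proof}
Let $\mathcal D$ be the set of currents $S+P+\ddb\phi$, where $S\in\cK$, $P$ is a positive $(1,1)$-current and $\phi$ is a real distribution. We have to show that $10\theta\in\mathcal D$.

The set $\mathcal D$ is convex, and we check that it is weakly closed. First, $\cK$ is closed, bounded and convex in $L^2$, hence weakly compact. Along a convergent net in $\mathcal D$, pairing with $\theta^{n-1}$ shows that the masses of the currents $P$ are eventually bounded. So $S$ and $P$ converge along a subnet. Finally, the image of $\ddb$ is closed by the $\partial\bar\partial$-lemma.

Suppose that $10\theta\notin\mathcal D$. By the Hahn--Banach theorem, there is a smooth real $(n-1,n-1)$-form $G$ with
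\[
10\int_Z\theta\wedge G<\inf_{R\in\mathcal D}\int_ZR\wedge G.
\]
This forces $\partial\bar\partial G=0$ and $G\geq0$, and the infimum is then the infimum over $\cK$. After adding a small multiple of $\theta^{n-1}$, we may assume that $G>0$.

Define a positive volume form $h$ by $h(x)=\min_{S\in\cK_x}S\wedge G(x)$. It is lower semi-continuous, because $\bigcup_x\cK_x$ is compact. Each $S\in\cK_x$ is a limit of the forms $(1-s)S+s\kappa\theta_x$ with $s>0$, on which $F_u<1$. Such a form extends to a local section of the sets $\cK_y$, by keeping its matrix constant in a smooth $\theta$-unitary frame. Hence $h$ is continuous, and a partition of unity shows that $\inf_{\cK}\int S\wedge G=\int h$. We can therefore choose a smooth volume form $h'$ with
\begin{equation}\label{separate}
0<h'\leq h,\qquad 10\int_Z\theta\wedge G<\int_Zh'.
\end{equation}

We now place the Monge--Amp\`ere mass according to $h'$. By Yau's theorem \cite{Yau78}, there is a K\"ahler form $\chi\in[\theta]$ solving the twisted equation
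\[
\chi^n=\frac{\int_Z\theta^n}{\int_Zh'}\,h'.
\]
Since $u$ is closed, \eqref{numerical} gives $\int F_u(\chi)\chi^n\leq\int\chi^n$. So the set $W=\{F_u(\chi)\leq2\}$ carries at least half of the mass of $h'$. On $W$ we have $F_u(4\chi)\leq\frac12$. By Lemma \ref{cone}b, at each $x\in W$ the form $4\chi+\theta$ dominates an element of $\cK_x$. Thus $(4\chi+\theta)\wedge G\geq h'$ on $W$. Using $\partial\bar\partial G=0$, we get
\[
5\int_Z\theta\wedge G=\int_Z(4\chi+\theta)\wedge G\geq\int_Wh'\geq\frac12\int_Zh',
\]
which contradicts \eqref{separate}.
\end{proof}

\begin{prop}[Regularization and gluing]\label{glue}
There are a modification $\mu:Y\to Z$, with $Y$ a compact K\"ahler manifold, and a smooth closed $(1,1)$-form $a\geq\mu^*\theta$ on $Y$ with the following properties. The form $a$ satisfies $\Gamma_{\mu^*u}$ on a dense open set, and $53\mu^*[\theta]-[a]$ is the class of an effective real divisor.
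\end{prop}

\begin{proof}
Let $T=10\theta+\ddb\varphi\geq S$, with $S\in\cK$, be given by Proposition \ref{mass}. Let $\varrho(z,x)$ be the multiple of the squared $\theta$-distance whose complex Hessian at a point $(x,x)$ of the diagonal is $(\zeta,\zeta')\mapsto2\kappa\,\theta_x(\zeta-\zeta')$.

Each point of $Z$ is the center of coordinate balls $U\Subset U^+$ with the three properties below. In them, $\theta_0$ is the constant form equal to $\theta$ at the center, and $\cK_U$ is the closed convex hull, taken in the coordinates, of the sets $\cK_x$ with $x\in U^+$.
\begin{enumerate}
\item[(i)] We have $\theta=\ddb\psi$ on $U^+$ for a smooth function $\psi$.
\item[(ii)] For $S'\in\cK_U$ and $z\in U$, we have $\frac12\theta_0\leq S'\leq2\kappa\theta_0$ and $F_{u(z)}(S')\leq2$.
\item[(iii)] On $U^+\times U^+$, the function $\varrho(z,x)+\psi(z)+\psi(x)$ is smooth and its complex Hessian is at least $2\kappa\,\theta_0(\zeta-\zeta')$.
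\end{enumerate}
Indeed, (ii) holds for small balls by continuity and the convexity of $F_u$. Property (iii) holds for small balls because the inequality is strict at the center.

For an integer $k\geq1$ and $z\in U$, define
\begin{align*}
\Phi(z,x)&=\varphi(x)+11\psi(x)+\varrho(z,x)+\psi(z),\\
K(z)&=\sup\Big\{|g(z)|^2:\ g\in\mathcal O(U),\ \int_U|g|^2e^{-k\Phi(z,\cdot)}\leq1\Big\},\\
\varphi_U&=\tfrac1k\log K-12\psi,
\end{align*}
where the integral is with respect to Lebesgue measure.

\emph{The singularities of $\varphi_U$.} Let $\mathcal I$ be the sheaf of holomorphic germs $g$ on $Z$ such that $|g|^2e^{-k\varphi}$ is locally integrable. By Nadel's theorem and its proof \cite[Chapter 5]{Dem12}, $\mathcal I$ is a non-zero coherent ideal, generated on $U$ by the Hilbert space $H=\mathcal O(U)\cap L^2(e^{-k\varphi})$. By Hironaka's theorem, there is a composition $\mu:Y\to Z$ of blow-ups with smooth centers such that $\mathcal I\cdot\mathcal O_Y=\mathcal O_Y(-D)$ for an effective divisor $D$.

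The weights $e^{-k\Phi(z,\cdot)}$ define equivalent inner products on $H$, which depend smoothly on $z$. The number $K(z)$ is the squared dual norm of the evaluation $\mathrm{ev}_z\in H^*$. If $\sigma$ is a local equation of $D$, then $y\mapsto\mathrm{ev}_{\mu(y)}/\sigma(y)$ extends across $D$ as a weakly holomorphic, hence holomorphic, map to $H^*$. This map has no zeros, since $H$ generates $\mathcal I$. Therefore
\begin{equation}\label{smooth}
\varphi_U\circ\mu-\tfrac1k\log|\sigma|^2\quad\text{is smooth.}
\end{equation}
In the same way, $\varphi_U$ is smooth outside the zero set $V$ of $\mathcal I$.

\emph{The cone condition.} We claim that at each point of $U\setminus V$,
\begin{equation}\label{curvature}
12\theta+\ddb\varphi_U=\tfrac1k\ddb\log K\geq\tfrac12S'\quad\text{for some }S'\in\cK_U.
\end{equation}
Let $\Phi_r$ be obtained from $\Phi$ by replacing the plurisubharmonic function $\varphi+10\psi$ with its mollification at a small scale $r$. Let $K_r$ be the corresponding function, which is smooth and positive. The mollification $S^r$ of $S$ takes its values in $\cK_U$. By (ii) and (iii), the complex Hessian of $\Phi_r$ at $(z,x)$ is at least
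\begin{equation}\label{hessian}
S^r_x(\zeta')+S^r_x(\zeta-\zeta')\geq\tfrac12S^r_x(\zeta).
\end{equation}
In particular, $\Phi_r$ is strictly plurisubharmonic in $x$.

Fix $z_0\in U$, and let $g$ be a function of norm one attaining $K_r(z_0)$. Given a vector $\zeta$, put $\Psi(t,x)=k\Phi_r(z_0+t\zeta,x)$ for small $t\in\mathbb C$. Derivatives in $t$ are taken at $t=0$. Let $g_1$ be the orthogonal projection of $\Psi_tg$ onto the holomorphic functions in $L^2(e^{-\Psi(0,\cdot)})$, and put $\nu(t)=\int_U|g+tg_1|^2e^{-\Psi(t,\cdot)}$. Then $\nu(0)=1$, $\nu_t=0$, and
\[
\nu_{t\bar t}=\int_U\big(|\Psi_tg-g_1|^2-\Psi_{t\bar t}|g|^2\big)e^{-\Psi}.
\]
The function $\Psi_tg-g_1$ is the solution of least norm of $\bar\partial w=g\,\bar\partial_x\Psi_t$. H\"ormander's $L^2$ estimate \cite[Chapter 5]{Dem12} therefore gives
\[
-\nu_{t\bar t}\geq\int_U\big(\Psi_{t\bar t}-|\bar\partial_x\Psi_t|^2\big)|g|^2e^{-\Psi},
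\]
where $\bar\partial_x\Psi_t$ is measured in the metric $\ddb\Psi(0,\cdot)$. The expression in parentheses is the minimum over $\zeta'$ of the Hessian of $k\Phi_r$ on $(\zeta,\zeta')$. By \eqref{hessian}, it is at least $\frac k2S^r_x(\zeta)$. On the other hand,
\[
\log K_r(z_0+t\zeta)\geq\log|(g+tg_1)(z_0+t\zeta)|^2-\log\nu(t),
\]
with equality at $t=0$, and the first term on the right is harmonic near $t=0$. Since $g$ does not depend on $\zeta$, we conclude that
\[
\tfrac1k\ddb\log K_r(z_0)\geq\tfrac12\int_US^r_x\,|g(x)|^2e^{-k\Phi_r(z_0,x)}.
\]
The integral is an average of elements of $\cK_U$, so it lies in $\cK_U$.

As $r\downarrow0$ we have $\Phi_r\downarrow\Phi$, and $K_r\downarrow K$ by Montel's theorem and Fatou's lemma. By Dini's theorem, $\log K_r\to\log K$ locally uniformly on $U\setminus V$. The Hermitian forms that dominate an element of $\frac12\cK_U$ make up a closed convex set, so the condition of taking values in this set passes to distributional limits. This proves \eqref{curvature}.

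\emph{Comparison on overlaps.} Choose finitely many such balls $U_i$, and concentric balls $U_i''\Subset U_i'\Subset U_i$, so that the $U_i''$ cover $Z$. Write $\psi_i,\Phi_i,K_i,\varphi_i$ for the corresponding functions. We claim that
\begin{equation}\label{overlap}
|\varphi_i-\varphi_j|\leq C/k\quad\text{on }(\overline{U_i'}\cap\overline{U_j'})\setminus V,
\end{equation}
with $C$ independent of $k$.

Each point $z$ of this set is the center of a ball in the $j$-th chart, of a fixed radius, that is contained in $U_i\cap U_j$. On this ball, $\psi_j-\psi_i=\operatorname{Re}w$ with $w$ holomorphic. Let $g$ attain $K_i(z)$, and put $\tilde g(x)=g(x)e^{k(11w(x)+w(z))/2}$. Then
\[
|\tilde g|^2e^{-k\Phi_j(z,\cdot)}=|g|^2e^{-k\Phi_i(z,\cdot)},\qquad|\tilde g(z)|^2=K_i(z)e^{12k(\psi_j-\psi_i)(z)}.
\]
Let $\beta$ be a translate of a fixed cut-off function, supported in the ball and equal to $1$ on the concentric ball of half the radius. Solve $\bar\partial g'=\tilde g\,\bar\partial\beta$ on $U_j$, using H\"ormander's estimate with the weight
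\[
k\Phi_j(z,x)+2n\log|x-z|+|x|^2.
\]
The logarithmic pole forces $g'(z)=0$. The last two terms of the weight are bounded on the support of $\bar\partial\beta$ and bounded above on $U_j$. So $\beta\tilde g-g'$ is holomorphic on $U_j$, takes the value $\tilde g(z)$ at $z$, and has norm in $L^2(e^{-k\Phi_j(z,\cdot)})$ bounded independently of $k$ and $z$. Hence $K_j(z)\geq e^{-C}|\tilde g(z)|^2$. This inequality and the symmetric one give \eqref{overlap}.

\emph{Gluing.} Choose smooth functions $-1\leq\chi_i\leq0$ on $Z$, with $\chi_i=0$ on $U_i''$ and $\chi_i=-1$ outside a compact subset of $U_i'$. Fix $s>0$ such that $s\ddb\chi_i\geq-\theta$ for all $i$, and then fix $k$ with $C/k<s/2$.

For $z\notin V$, let $\tilde\varphi(z)$ be the regularized maximum of the numbers $\varphi_i(z)+s\chi_i(z)$, over those $i$ with $z\in U_i'$. We take the regularization so fine that entries lying more than $s/4$ below the maximum have no effect. By \eqref{overlap}, the $i$-th entry has no effect near $\partial U_i'$. So $\tilde\varphi$ is smooth on $Z\setminus V$.

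The regularized maximum is convex and non-decreasing, and it commutes with adding the same number to all entries. Hence on $Z\setminus V$ the form $\Theta=13\theta+\ddb\tilde\varphi$ dominates, at each point, a convex combination of the forms $12\theta+\ddb\varphi_i$. By \eqref{curvature}, (ii) and Lemma \ref{cone}a, we have $\Theta>0$ and $F_u(\Theta)\leq2^{p+1}$ there. Thus $4\Theta$ satisfies $\Gamma_u$ on $Z\setminus V$.

By \eqref{smooth} and the same commutation property, $\tilde\varphi\circ\mu-\frac1k\log|\sigma|^2$ is smooth. So $\mu^*\Theta$ extends from $Y\setminus D$ to a smooth, closed, semi-positive form $\Theta'$ on $Y$. By the Poincar\'e--Lelong formula, $[\Theta']=13\mu^*[\theta]-\frac{2\pi}k[D]$. The form $a=4\Theta'+\mu^*\theta$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{index}]
The Khovanskii--Teissier inequalities give $\delta_p>0$ and $\varepsilon:=\sqrt{\delta_{p-1}\delta_{p+1}}\leq\delta_p$. By continuity, we may assume that $A$ and $B$ contain K\"ahler forms $\theta$ and $\vartheta$. We may also assume that $u$ and $v$ are non-zero, and scale them so that $u\cdot A^q=A^n$ and $B^p\cdot v=B^n$.

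Apply Proposition \ref{glue} to $(\theta,u)$, and to $(\vartheta,v)$ with $p$ and $q$ exchanged. Pull the two resulting forms back to a compact K\"ahler modification $Y$ dominating both modifications, and call them $a_0$ and $b_0$. We omit pull-backs from the notation. The classes $53A-[a_0]$ and $53B-[b_0]$ are effective, and $a_0,b_0,\theta,\vartheta$ are semi-positive. Replacing one factor at a time, we find that $\int_Ya_0^j\wedge b_0^{n-j}\leq53^n\delta_j$. Add a small K\"ahler form to $a_0$ and to $b_0$. This gives K\"ahler forms $a$ and $b$ with
\[
\int_Ya^j\wedge b^{n-j}\leq54^n\delta_j\qquad\text{for all }j.
\]
By Lemma \ref{cone}a and continuity, $|u|_a\leq C_n$ and $|v|_b\leq C_n$ on all of $Y$. Since $0\leq\theta\leq a$ and $0\leq\vartheta\leq b$, we also have $|\theta^p|_a\leq C_n$ and $|\vartheta^q|_b\leq C_n$.

Now apply Proposition \ref{bounded} to each entry of the matrix
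\[
\begin{pmatrix}\int u\wedge v&\int u\wedge\vartheta^q\\ \int\theta^p\wedge v&\int\theta^p\wedge\vartheta^q\end{pmatrix}
=\begin{pmatrix}\int_Z u\wedge v&u\cdot B^q\\ A^p\cdot v&\delta_p\end{pmatrix}.
\]
It shows that this matrix is the sum of a matrix of rank at most one, with entries bounded by $C_n\delta_p$, and a matrix with entries bounded by $C_n\varepsilon$. Its determinant therefore has modulus at most $C_n(\delta_p\varepsilon+\varepsilon^2)\leq2C_n\delta_p\varepsilon$. Dividing by $\delta_p$ proves the theorem.
\end{proof}

\section{Proof of Theorem \ref{main}}

We may assume that $\rho<\lambda_p$, so that $\tau=\rho/\lambda_p<1$. In this section $C$ may depend on $X$, $\omega$, $f$ and $\rho$, but not on $N$, $u$ or $v$. Put
\[
d_N=\deg_p(f^N),\qquad \varepsilon_N=\sqrt{\deg_{p-1}(f^N)\deg_{p+1}(f^N)},\qquad I_N(u,v)=\int(f^N)^*u\wedge v.
\]
The numbers $d_N$ are positive. The $N$-th roots of $\varepsilon_N/d_N$ and of $\varepsilon_N/d_{N+1}$ converge to $\sqrt{\lambda_{p-1}\lambda_{p+1}}/\lambda_p<\tau$. Hence
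\begin{equation}\label{ratio}
\varepsilon_N\leq C\tau^N\min(d_N,d_{N+1}).
\end{equation}
Define linear forms on $\cZ^p$ and $\cZ^q$ by
\[
x_N(u)=\frac{I_N(u,\omega^q)}{d_N},\qquad y_N(v)=\frac{I_N(\omega^p,v)}{d_N}.
\]
Then $x_N(\omega^p)=y_N(\omega^q)=1$. On the positive cones, $x_0(u)=\|u\|$ and $y_0(v)=\|v\|$.

\begin{lem}\label{iterate}
For all $u\in\cP^p$, $v\in\cP^q$ and $N\geq0$,
\begin{align}
\Big|\frac{I_N(u,v)}{d_N}-x_N(u)y_N(v)\Big|&\leq C\tau^N\|u\|\,\|v\|,\label{product}\\
|x_{N+1}(u)-x_N(u)|&\leq C\tau^N\|u\|.\label{cauchy}
\end{align}
\end{lem}

\begin{proof}
We work on a model $Z$ on which all the forms below are smooth. The classes of the forms $(f^j)^*\omega$ are nef there, with top self-intersection $\lambda_n^j>0$.

Apply Theorem \ref{index} to $A=[(f^N)^*\omega]$, $B=[\omega]$ and the forms $(f^N)^*u$ and $v$. We have $\delta_j=\deg_j(f^N)$. By the change of variables formula,
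\[
\frac{(f^N)^*u\cdot A^q}{A^n}=\|u\|,\qquad\frac{B^p\cdot v}{B^n}=\|v\|.
\]
So $|I_N(u,v)-d_Nx_N(u)y_N(v)|\leq C_n\varepsilon_N\|u\|\,\|v\|$, and \eqref{product} follows from \eqref{ratio}.

Next apply Theorem \ref{index} to $A=[(f^{N+1})^*\omega]$, $B=[f^*\omega]$ and the forms $u'=(f^{N+1})^*u$ and $\omega^q$. This time $\delta_j=\lambda_n\deg_j(f^N)$, and
\[
u'\cdot B^q=\lambda_nd_Nx_N(u),\qquad A^p\cdot\omega^q=d_{N+1},\qquad\frac{u'\cdot A^q}{A^n}=\|u\|,\qquad\frac{B^p\cdot\omega^q}{B^n}=\frac{d_1}{\lambda_n}.
\]
We obtain $d_{N+1}|x_{N+1}(u)-x_N(u)|\leq C_nd_1\varepsilon_N\|u\|$, and \eqref{cauchy} follows from \eqref{ratio}.
\end{proof}

By \eqref{cauchy}, the $x_N$ converge pointwise to a linear form $\ell_-$ with $\ell_-(\omega^p)=1$. For $u\in\cP^p$ we have
\begin{equation}\label{xlimit}
|x_N(u)-\ell_-(u)|\leq C\tau^N\|u\|,\qquad 0\leq\ell_-(u)\leq C\|u\|.
\end{equation}
Take $u=f^*\omega^p$, for which $x_N(u)=d_{N+1}/d_N$. These ratios converge, and their limit must be $\lim d_N^{1/N}=\lambda_p$. Thus $d_{N+1}/(\lambda_pd_N)=1+O(\tau^N)$. The product of these positive numbers converges to some $c>0$, and
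\begin{equation}\label{degree}
d_N=c\lambda_p^N\big(1+O(\tau^N)\big).
\end{equation}

Now take $u=f^*\omega^p$ in \eqref{product}. Since $I_N(f^*\omega^p,v)=d_{N+1}y_{N+1}(v)$, we get
\[
\frac{d_{N+1}}{d_N}\,|y_{N+1}(v)-y_N(v)|\leq C\tau^N\|v\|.
\]
The ratios $d_{N+1}/d_N$ are bounded away from zero. So the $y_N$ converge to a linear form $y$ with $y(\omega^q)=1$, and the analogue of \eqref{xlimit} holds for them. Inserting these estimates and \eqref{degree} in \eqref{product} gives
\[
|I_N(u,v)-c\lambda_p^N\ell_-(u)y(v)|\leq C\lambda_p^N\tau^N\|u\|\,\|v\|.
\]
None of $c$, $\ell_-$ and $y$ depends on $\rho$. Theorem \ref{main} follows, with $\ell_+=cy$. \qed

\begin{proof}[Proof of Corollary \ref{spectral}]
Part a is \eqref{degree}.

b. The action of $(f^N)^*$ on $H^{p,p}(X,\mathbb R)$ is defined by $(f^N)^*[u]\cdot[v]=I_N(u,v)$ for closed forms $u,v$ on $X$. Every closed real form of bidegree $(j,j)$ on $X$ is a difference of closed, strongly positive ones. So for $\rho_0<\rho<\lambda_p$, Theorem \ref{main} and stability give
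\[
(f^*)^N=\lambda_p^N\Pi+O(\rho^N),\qquad\text{where }\Pi[u]\cdot[v]=\ell_-(u)\ell_+(v).
\]
The operator $\Pi$ has rank one. Being the limit of $(f^*/\lambda_p)^N$, it satisfies $\Pi^2=\Pi$ and $f^*\Pi=\Pi f^*=\lambda_p\Pi$. On the invariant hyperplane $\ker\Pi$ we have $(f^*)^N=O(\rho^N)$. Letting $\rho\downarrow\rho_0$ proves the claim.

c. Fix $\rho$ with $\rho_0<\rho<\min(|z|,\lambda_p)$. If a basepoint free form is the limit of a net $v_i\in\cP^q$, then the masses $\|v_i\|$ converge. So the numbers $\ell_+(v_i)$ are eventually bounded, and they converge along a subnet. The constant in Theorem \ref{main} does not depend on $v_i$, so its estimate passes to the limit. Taking linear combinations, we find $m\in\mathbb C$ such that for every $u\in\cZ^p$,
\[
z^N\ell(u)=\ell\big((f^N)^*u\big)=m\lambda_p^N\ell_-(u)+O(\rho^N).
\]
If $m=0$, then $\ell=0$, which is excluded. Hence $(z/\lambda_p)^N\ell(\omega^p)\to m\neq0$. This forces $z=\lambda_p$, and then $\ell=m\ell_-$.
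\end{proof}

\begin{proof}[Proof of Corollary \ref{ergodic}]
For an automorphism we have $\lambda_0=\lambda_n=1$. So the dominant degree $\lambda_p$ has $1\leq p\leq n-1$, and it satisfies \eqref{gap}. By Corollary \ref{spectral}b, the action on cohomology is simple. In fact, $\lambda_p$ is the only eigenvalue of maximal modulus on all of $H^*(X,\mathbb C)$, since the spectral radius of $f^*$ on $H^{r,s}(X)$ is at most $\sqrt{\lambda_r\lambda_s}$ \cite{Din05}.

For an automorphism with simple action on cohomology, Dinh and Sibony \cite{DS10} construct an invariant probability measure which is mixing, hyperbolic and of maximal entropy $\log\lambda_p$. De Th\'elin and Dinh \cite{DTD12} prove that it is the only invariant probability measure of maximal entropy.
\end{proof}

\begin{thebibliography}{DTD12}

\bibitem[Ale38]{Ale38} A. D. Alexandrov, \emph{Zur Theorie der gemischten Volumina von konvexen K\"orpern IV}, Mat. Sbornik 3 (1938).

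\bibitem[Bal21]{Bal21} A. Ballal, \emph{The supercritical deformed Hermitian Yang--Mills equation on compact projective manifolds}, arXiv preprint (2021).

\bibitem[Ber09]{Ber09} B. Berndtsson, \emph{Curvature of vector bundles associated to holomorphic fibrations}, Ann. of Math. 169 (2009).

\bibitem[BFJ08]{BFJ08} S. Boucksom, C. Favre and M. Jonsson, \emph{Degree growth of meromorphic surface maps}, Duke Math. J. 141 (2008).

\bibitem[Buc99]{Buc99} N. Buchdahl, \emph{On compact K\"ahler surfaces}, Ann. Inst. Fourier 49 (1999).

\bibitem[Che21]{Che21} G. Chen, \emph{The J-equation and the supercritical deformed Hermitian--Yang--Mills equation}, Invent. Math. 225 (2021).

\bibitem[Chi16]{Chi16} I. Chiose, \emph{The K\"ahler rank of compact complex manifolds}, J. Geom. Anal. 26 (2016).

\bibitem[DF21]{DF21} N.-B. Dang and C. Favre, \emph{Spectral interpretations of dynamical degrees and applications}, Ann. of Math. 194 (2021).

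\bibitem[DP21]{DP21} V. Datar and V. P. Pingali, \emph{A numerical criterion for generalised Monge--Amp\`ere equations on projective manifolds}, Geom. Funct. Anal. 31 (2021).

\bibitem[Dem92]{Dem92} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992).

\bibitem[Dem12]{Dem12} J.-P. Demailly, \emph{Analytic Methods in Algebraic Geometry}, International Press, 2012.

\bibitem[DP04]{DP04} J.-P. Demailly and M. P\u{a}un, \emph{Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. 159 (2004).

\bibitem[DTD12]{DTD12} H. De Th\'elin and T.-C. Dinh, \emph{Dynamics of automorphisms on compact K\"ahler manifolds}, Adv. Math. 229 (2012).

\bibitem[Din05]{Din05} T.-C. Dinh, \emph{Suites d'applications m\'eromorphes multivalu\'ees et courants laminaires}, J. Geom. Anal. 15 (2005).

\bibitem[DS05]{DS05} T.-C. Dinh and N. Sibony, \emph{Une borne sup\'erieure pour l'entropie topologique d'une application rationnelle}, Ann. of Math. 161 (2005).

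\bibitem[DS10]{DS10} T.-C. Dinh and N. Sibony, \emph{Super-potentials for currents on compact K\"ahler manifolds and dynamics of automorphisms}, J. Algebraic Geom. 19 (2010).

\bibitem[FM24]{FM24} H. Fang and B. Ma, \emph{On a fully nonlinear elliptic equation with differential forms}, Adv. Math. (2024).

\bibitem[FW12]{FW12} C. Favre and E. Wulcan, \emph{Degree growth of monomial maps and McMullen's polytope algebra}, Indiana Univ. Math. J. 61 (2012).

\bibitem[Gro90]{Gro90} M. Gromov, \emph{Convex sets and K\"ahler manifolds}, in Advances in Differential Geometry and Topology, World Scientific, 1990.

\bibitem[Gue10]{Gue10} V. Guedj, \emph{Propri\'et\'es ergodiques des applications rationnelles}, Panor. Synth\`eses 30, Soc. Math. France, 2010.

\bibitem[Lam99]{Lam99} A. Lamari, \emph{Courants k\"ahl\'eriens et surfaces compactes}, Ann. Inst. Fourier 49 (1999).

\bibitem[Liu26]{Liu26} J. Liu, \emph{The $J$-equation at the birational minimal slope}, arXiv:2609.28411.

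\bibitem[Pop16]{Pop16} D. Popovici, \emph{Sufficient bigness criterion for differences of two nef classes}, Math. Ann. 364 (2016).

\bibitem[Tru14]{Tru14} T. T. Truong, \emph{The simplicity of the first spectral radius of a meromorphic map}, Michigan Math. J. 63 (2014).

\bibitem[Xia15]{Xia15} J. Xiao, \emph{Weak transcendental holomorphic Morse inequalities on compact K\"ahler manifolds}, Ann. Inst. Fourier 65 (2015).

\bibitem[Xie24]{Xie24} J. Xie, \emph{Algebraic dynamics and recursive inequalities}, arXiv preprint (2024).

\bibitem[Yau78]{Yau78} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math. 31 (1978).

\end{thebibliography}

\end{document}
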